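\documentclass[12pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mc}{\mathcal}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\dep}{\mathrm{dep}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

\title{Parallel Repetition for GHZ-Supported Games\\ with No Dependence on the Answer Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
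Let $\mc G$ be a 3-player game of value less than 1 whose questions are uniform over the triples $x,y,z\in\F_2$ with $x+y+z=0$. We show that
\[ \val(\mc G^{\otimes n})\le 2n^{-c}\qquad\text{for every } n\ge1, \]
where $c>0$ is an absolute constant. The answer sets and the predicate are arbitrary, and may depend on $n$. The stretched exponential bound of Liu, Lovett and Mittal, and the exponential bound found since, apply only once $n$ is large in terms of the game. We also treat non-uniform distributions on this support, and prove a concentration bound.

These results follow from a polynomial bound for the square problem: a subset of $\F_2^n\times\F_2^n$ with no nontrivial axis-parallel square has density at most $2n^{-c}$. The main tool is a local inverse theorem, with polynomial bounds, for the box norm in the directions $(1,0)$, $(0,1)$, $(1,1)$.
\end{abstract}

\tableofcontents

\section{Introduction}

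A $k$-player game $\mc G$ consists of a distribution on $k$-tuples of questions, and a predicate. Each player sees one question and returns an answer, and the predicate decides from all the questions and answers whether the players have won. Their best winning probability is the value $\val(\mc G)$. In the parallel repetition $\mc G^{\otimes n}$, they receive $n$ independent question tuples at once and must win every copy.

Suppose that $\val(\mc G)<1$. With two players, $\val(\mc G^{\otimes n})$ decays exponentially~\cite{Raz98}. With more players, the only general result for a long time was Verbitsky's~\cite{Ver96}, which gives a very slow decay through the density Hales--Jewett theorem~\cite{FK91,Pol12}. Dinur, Harsha, Venkat and Yuen~\cite{DHVY17} proposed the GHZ game as a test case. Its questions range over
\[ \mc S=\{(x,y,z)\in\F_2^3: x+y+z=0\}, \]
and we call any game whose query distribution has support $\mc S$ \emph{GHZ-supported}. Polynomial decay for these games was proved in~\cite{HR20,GHMRZ21}. Liu, Lovett and Mittal~\cite{LLM26} improved this to
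\[ \val(\mc G^{\otimes n})\le\exp(-n^c)\qquad\text{for } n\ge N(\mc G). \]
Exponential decay was obtained for the GHZ game itself~\cite{BKM23} and for all XOR games~\cite{BM26}. Recently, a bound $\exp(-c(\mc G)\,n)$ was proved for every multiplayer game~\cite{Gem26}; see the exposition~\cite{Mit26}.

This determines the order of decay for a fixed game. However, apart from Verbitsky's, each of these arguments for general predicates pays for the size of the answer sets. The exponent in~\cite{HR20,GHMRZ21}, the threshold $N(\mc G)$ and the rate $c(\mc G)$ all depend on it. They give no decay when answers have $n$ bits, so that a single answer can spell out a player's entire input.

We remove the dependence on the game.

\begin{theorem}[Parallel Repetition with Arbitrary Answers]\label{thm:main}
There are absolute constants $c,C>0$ with the following property. Let $\mc G$ be a GHZ-supported game with $\val(\mc G)<1$, in which each triple of $\mc S$ has probability at least $\theta$. Then, for every $n\ge1$,
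\[ \val(\mc G^{\otimes n})\le C(\theta n)^{-c}. \]
If the query distribution is uniform, then $\val(\mc G^{\otimes n})\le 2n^{-c}$.
\end{theorem}

The concentration bound of~\cite{LLM26} has a counterpart of the same kind.

\begin{theorem}[Concentration with Arbitrary Answers]\label{thm:conc}
For each $\epsilon\in(0,1)$ there are $c,C>0$, depending only on $\epsilon$, with the following property. If the questions of $\mc G$ are uniform over $\mc S$, then any strategy for $\mc G^{\otimes n}$ wins at least $(\val(\mc G)+\epsilon)n$ coordinates with probability at most $Cn^{-c}$.
\end{theorem}

Bounds that ignore the answer sets amount to density theorems~\cite{HHR16,Mit25}. Here the relevant configuration is the \emph{square}
\[ \{(x,y),\ (x+w,y),\ (x,y+w),\ (x+w,y+w)\}\subseteq\F_2^n\times\F_2^n, \]
which is \emph{nontrivial} if its width $w$ is nonzero. Mittal~\cite{Mit25} showed that the extremal problem for squares captures exactly the repeated value of games with uniform GHZ questions and large answer sets. Most of our work goes into the following statement.

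\begin{theorem}[Square-Free Sets]\label{thm:squares}
There is an absolute constant $c>0$ such that every subset of $\F_2^n\times\F_2^n$ with no nontrivial square has density at most $2n^{-c}$.
\end{theorem}

The published bounds that we know for this problem come from the density Hales--Jewett theorem or from hypergraph regularity, and decay more slowly than any iterated logarithm. For corners, which omit one point of the square, the density is at most $\exp(-n^{c})$~\cite{JLLOS25}. For another four-point pattern, the L-shape in $\F_p^n\times\F_p^n$, Peluse~\cite{Pel24} proved an iterated logarithmic bound.

Squares are governed by a box norm along three linearly dependent directions. Austin~\cite{Aus13} studied its extremal case, and inverse theorems for it have appeared very recently~\cite{Box26,Zie26}. Our application needs polynomial bounds, so we prove a local inverse theorem with such bounds, without using these works.

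For a fixed game and large $n$, Theorem~\ref{thm:main} is weaker than~\cite{LLM26,Gem26}. The gain is that it holds for all games at once. One would like the uniform bound to be $\exp(-\Omega(n))$, which would also give an exponential bound for corners in $\F_2^n\times\F_2^n$. We prove neither this nor a uniform bound $\exp(-n^c)$, and leave both open.

\subsection{Organization}

Section~\ref{sec:overview} outlines the argument, and Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:mixing} shows how to make colorings pseudorandom. The inverse theorem is proved in Section~\ref{sec:inverse}, and Theorem~\ref{thm:squares} in Section~\ref{sec:count}. Sections~\ref{sec:games} and~\ref{sec:conc} deduce Theorems~\ref{thm:main} and~\ref{thm:conc}.

\section{Overview}\label{sec:overview}

\subsection{High-Level Approach}

As in~\cite{GHMRZ21,LLM26}, a strategy for $\mc G^{\otimes n}$ that wins on all four points of a nontrivial square yields a perfect strategy for $\mc G$. So we must find a square in an arbitrary set $A$ of density $\alpha=n^{-c}$.

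We follow the energy increment scheme that Green and Tao~\cite{GT12} used for four-term progressions. After passing to cosets of codimension $\alpha^{-O(1)}$, we approximate $\ind_A$ by a function
\begin{equation}\label{eq:model}
F\big(\xi(x),\ \eta(y),\ \zeta(x+y),\ B_1(x,y),\dots,B_k(x,y)\big),
\end{equation}
where $\xi,\eta,\zeta$ are colorings and the $B_i$ are bilinear forms. Then we count squares in the approximation.

\subsection{Step 1: Finding Structure}

The inverse theorem says that a function with large box norm correlates locally with a function like~\eqref{eq:model}. To prove it, we attach to each point $(x,y)$ a short list of functions on the diagonal line through it, which we call a frame. Frames at points of one line agree approximately, up to a unitary matrix.

After two changes of frame, these matrices become approximate symmetries of a single 4-linear form, and each can be moved from the first argument of the form to either of two others. This forces them to have a common approximate eigenvector. The eigenvalues define a function of box norm almost 1, whose structure is easy to determine. The argument is a finitary relative of the analysis of compact extensions in ergodic theory~\cite{CL84,HK05}.

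\subsection{Step 2: Counting Squares}

A square carries six colors, two from each coloring. We arrange that they are nearly independent. We also arrange that the four values of each form are nearly uniform subject to their one forced relation: they sum to $B_i(w,w)$. A convexity argument then gives $\alpha^{O(1)}$ for the density of squares.

\paragraph{Why is the bound polynomial?} There are two places where one could lose an exponential. First, our colorings have exponentially many colors, so making every class Fourier-uniform would be too costly. Almost-periodicity gives what we need at a cost polynomial in the number of \emph{bits} in a color. Second, making a high-rank form vanish can halve the dimension. We keep such forms and count squares in their presence.

\section{Preliminaries}\label{sec:prelim}

Throughout, $H=\F_2^n$. Averages over finite sets are uniform, and $L^p$ norms use these averages. Vectors in $\C^m$ have the usual Euclidean norm. Implied constants are absolute. For random variables $X,Y$, put
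\[ \dep(X;Y)=\|P_{X,Y}-P_X\times P_Y\|_1 . \]
By Pinsker's inequality, their mutual information is $\Omega(\dep(X;Y)^2)$.

\subsection{Cells and Factors}

A \emph{cell} with \emph{direction} $V\le H$ is a product of two or four cosets of $V$. A \emph{subcell of codimension $d$} is a cell inside it whose direction has codimension $d$ in $V$. The subcells with a given direction partition the cell. A \emph{$t$-bit coloring} is a map taking at most $2^t$ values.

\begin{definition}[Factor]
A \emph{$(t,k)$-factor} $\mc B$ on a cell $X\times Y$ consists of $t$-bit colorings $\xi,\eta,\zeta$ of $X,Y,X+Y$, and bilinear forms $B_1,\dots,B_k:H\times H\to\F_2$. We write $\E(f|\mc B)$ for the conditional expectation of $f$ given the arguments of $F$ in~\eqref{eq:model}.
\end{definition}

Translating $(x,y)$ changes $B(x,y)$ by a function of $x$ plus a function of $y$, and bilinear forms on a subspace extend to $H$. So a statement about $(t,1)$-factors on $V\times V$ transfers to any cell $X\times Y$ with direction $V$, at the cost of one bit.

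\subsection{The Box Norm}

For $p=(x,y)$ and $s\in H$, write $p^s=(x+s,y+s)$. For real functions on a cell $C=X\times Y$ with direction $V$, define
\begin{align*}
\Sq_C(f_0,f_1,f_2,f_3)&=\E_{(x,y)\in C,\,w\in V}\, f_0(x,y)f_1(x+w,y)f_2(x,y+w)f_3(x+w,y+w),\\
\|f\|_C^8&=\E_{p\in C,\ h,k,s\in V}\prod_{e\in\{0,1\}^3}f\big(p+e_1(h,0)+e_2(0,k)+e_3(s,s)\big).
\end{align*}
Let $\Sq_C(f)=\Sq_C(f,f,f,f)$. If the eight copies of $f$ are replaced by different functions $f_e$, the Gowers--Cauchy--Schwarz inequality bounds the average by $\prod_e\|f_e\|_C$.

\begin{fact}\label{fact:gvn}
If $|f_i|\le1$ for all $i$, then $|\Sq_C(f_0,f_1,f_2,f_3)|\le\min_i\|f_i\|_C$.
\end{fact}
\begin{proof}
By symmetry, consider $i=0$. Substitute $x=u+s$, $y=v+s$ and $w=u+v+s+z$, where $u\in X$, $v\in Y$, $s\in V$ and $z\in X+Y$. The factors $f_1,f_2,f_3$ do not depend on $u,v,s$ respectively. Three applications of Cauchy--Schwarz remove them.
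\end{proof}

\subsection{Two Standard Inequalities}

\begin{fact}[Chang's Lemma~\cite{Cha02}]\label{fact:chang}
If $T\subseteq V$ has density $\tau$, the characters $\chi$ of $V$ with $|\E_{s\in T}\chi(s)|\ge1/2$ span a space of dimension $O(\log(2/\tau))$.
\end{fact}

\begin{fact}\label{fact:uhlmann}
Let $M,J$ be linear maps from $\C^m$ to a Hilbert space. Some unitary matrix $U$ satisfies $\|M-JU\|_{\HS}^2\le\|MM^*-JJ^*\|_{\tr}$.
\end{fact}
\begin{proof}
Put $P=MM^*$ and $Q=JJ^*$. By polar decomposition, the minimum over $U$ is $\tr P+\tr Q-2\|Q^{1/2}P^{1/2}\|_{\tr}\le\|P^{1/2}-Q^{1/2}\|_{\HS}^2$. This is at most $\|P-Q\|_{\tr}$ by the Powers--St{\o}rmer inequality~\cite{PS70}.
\end{proof}

\section{Mixing Colorings and Uniformization}\label{sec:mixing}

The following notion plays the role that algebraic spreadness plays in~\cite{LLM26}. In this section, $K\ge2$ is an integer.

\begin{definition}[Mixing]
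A coloring $\xi$ of a coset $X$ of $V$ is \emph{$K$-mixing} if, for every coset $X'$ of $V$ and every $K$-bit coloring $\eta$ of $X'$,
\[ \dep\big(\xi(x)\,;\,(x+u,\eta(u))\big)\le 1/K, \]
where $x\in X$ and $u\in X'$ are independent and uniform.
\end{definition}

\subsection{Uniformization}

We run the sampling argument of Croot and Sisask~\cite{CS10}, with the bootstrapping of Sanders~\cite{San12}, for all colors at once.

\begin{lemma}\label{lem:nonmixing}
If a $K$-bit coloring $\xi$ of a coset of $V$ is not $K$-mixing, then some $V'\le V$ of codimension $K^{O(1)}$ satisfies $\dep(\xi(x);x+V')\ge1/(4K)$.
\end{lemma}
\begin{proof}
Translate so that $X=X'=V$, and let $\eta$ witness the failure of mixing. The dependence in the definition is the average, over the class of $\eta$ containing $u$, of the conditional value of $\dep(\xi(x);x+u)$. Classes of density below $2^{-K}/(4K)$ contribute at most $1/(2K)$. Hence some $S\subseteq V$ of density at least $2^{-3K}$ has $\dep(\xi(x);x+u)\ge1/(2K)$ when $u$ is uniform in $S$.

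For a family $h=(h_c)$ of functions on $V$, indexed by the colors, put
\[ \Lambda(h)=\E_x h_{\xi(x)}(x)-\sum_c\Pr[\xi=c]\,\E h_c,\qquad N(h)=\E_x\max_c|h_c(x)|. \]
Then $N$ is a translation-invariant norm and $|\Lambda|\le2N$. We have shown that there are $g_c:V\to[-1,1]$ such that $h_c(x)=\E_{u\in S}\,g_c(x+u)$ satisfies $\Lambda(h)\ge1/(2K)$.

Let $\rho=1/(96K^2)$. Call $(u_1,\dots,u_k)\in V^k$ \emph{good} if the family $\frac1k\sum_j g_c(\cdot+u_j)$ is within $\rho$ of $h$ in the norm $N$. By Hoeffding's inequality and a union bound over the colors, a random tuple in $S^k$ has expected error $O(\sqrt{K/k})$. So half of $S^k$ is good, for some $k=K^{O(1)}$. By averaging, there is a tuple for which
\[ T=\{s\in V:(u_1+s,\dots,u_k+s)\text{ is good}\} \]
has density at least $2^{-3Kk-1}$. For $s,s'\in T$, the triangle inequality gives $N(h(\cdot+s+s')-h)\le2\rho$.

Let $h'$ be the average of the translates of $h$ by a sum of $6K$ independent elements of $T$. Then $N(h'-h)\le6K\rho=1/(16K)$. Let $V'$ be the annihilator of the characters in Fact~\ref{fact:chang}, which has codimension $O(Kk)$. Let $h''$ be the average of $h'$ over cosets of $V'$. By Parseval, $\|h'_c-h''_c\|_2\le2^{-6K}$ for each $c$, so $N(h'-h'')\le2^{-5K}\le1/(16K)$.

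Thus $\Lambda(h'')\ge1/(4K)$. Each $h''_c$ is bounded by 1 and constant on cosets of $V'$, so $\Lambda(h'')\le\dep(\xi(x);x+V')$.
\end{proof}

\begin{proposition}[Uniformization]\label{prop:unif}
Let $C=\prod_iX_i$ be a cell and $\Phi:C\to[-1,1]$. Take at most four $K$-bit colorings, each defined on some $X_i$ or on $X_1+X_2$. There is a subcell $C'$ of codimension $K^{O(1)}$ on which all the restricted colorings are $K$-mixing, and such that $\E_{C'}\Phi\ge\E_C\Phi-1/K$.
\end{proposition}
\begin{proof}
Give a subcell $C'$ the potential $\E_{C'}\Phi-\Sigma/(4K^2)$, where $\Sigma\in[0,4K]$ is the sum of the entropies of the restricted colorings. Start with $C'=C$. If some coloring is not $K$-mixing, split $C'$ along the subspace from Lemma~\ref{lem:nonmixing}. On average over the pieces, the mean of $\Phi$ is unchanged, no entropy increases, and one entropy drops by $\Omega(K^{-2})$. So we can move to a piece whose potential is larger by $\Omega(K^{-4})$.

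The potential lies in $[-2,1]$, so this stops after $O(K^4)$ steps. The final potential is at least the initial one, which gives the bound on $\E_{C'}\Phi$.
\end{proof}

\subsection{Moving All Colors to One}

Under a mixing coloring, a typical shift carries some point of almost every color class into one common class.

\begin{lemma}[Relocation]\label{lem:reloc}
Let $\xi$ be a $K$-bit, $K$-mixing coloring of a coset $X$ of $V$, and let $w\in V$ be uniform. Given $w$, one can sample a color $c$ and a map $x\mapsto\hat x$ on $X$, which depends on $x$ only through $\xi(x)$, such that for an independent uniform $x\in X$:
\begin{enumerate}
\item $\xi(\hat x)=\xi(x)$;
\item $\hat x$ is uniform on $X$ and independent of $w$;
\item $\Pr[\xi(\hat x+w)\ne c]\le1/K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\nu$ be the law of $\xi$, and let $\nu_{w,a}$ be the law of $\xi(u+w)$ for uniform $u\in\xi^{-1}(a)$. Mixing gives $\E_w\E_{a\sim\nu}\|\nu_{w,a}-\nu\|_1\le1/K$. Draw $c\sim\nu$. For each color $a$, draw $c_a\sim\nu_{w,a}$, optimally coupled with $c$. Then draw $u_a$ uniformly among the $u\in\xi^{-1}(a)$ with $\xi(u+w)=c_a$. Given $w$, the point $u_a$ is uniform in $\xi^{-1}(a)$. Take $\hat x=u_{\xi(x)}$.
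\end{proof}

We will apply this to several cosets of a cell with the same $w$, and with otherwise independent randomness. A uniform point of the cell is then relocated to a uniform point of the cell that is independent of $w$.

\section{A Polynomial Inverse Theorem}\label{sec:inverse}

\begin{theorem}\label{thm:inverse}
For $0<\delta\le1/2$ there is an integer $D=\delta^{-O(1)}$ with the following property. Let $f:H\times H\to[-1,1]$ satisfy $\|f\|_{H\times H}\ge\delta$. Then there are a subspace $V$ of codimension at most $D$, and a $(D,1)$-factor $\mc B_C$ on each cell $C\subseteq H\times H$ with direction $V$, such that
\[ \E_C\,\|\E(f|\mc B_C)\|_{L^2(C)}^2\ge1/D. \]
\end{theorem}

\subsection{Symmetries of a Multilinear Form}\label{sec:sym}

For a 4-linear form $\Theta$ on $\C^m$, let $\|\Theta\|$ be the maximum of $|\Theta|$ over unit vectors. For a quadruple $g=(g_1,\dots,g_4)$ of unitary matrices, let $(\Theta\circ g)(v_1,\dots,v_4)=\Theta(g_1v_1,\dots,g_4v_4)$. This operation preserves the norm.

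Fix $\Theta$ with $\|\Theta\|\le1$, and put $\rho(g)=\|\Theta\circ g-\Theta\|$. For a unitary matrix $N$, define
\[ \rho_2(N)=\min\rho(N,\cdot,1,1),\qquad \rho_3(N)=\min\rho(N,1,\cdot,1),\qquad \rho_*(N)=\min\rho(N,\cdot,\cdot,\cdot), \]
where the dots range over unitary matrices. All these functions are at most 2, subadditive under products, and invariant under inversion. The last three are at most the operator norm of $N-1$. Conjugating a quadruple keeps its identity entries, so
\begin{equation}\label{eq:conj}
\rho_j(PNP^{-1})\le\rho_j(N)+2\rho_*(P)\qquad(j=2,3).
\end{equation}

\begin{lemma}[Common Eigenvector]\label{lem:eigen}
Let $v_1,\dots,v_4$ be unit vectors with $\Theta(v_1,\dots,v_4)=\|\Theta\|=\mu>0$. If $\rho_2(N),\rho_3(N)\le\epsilon$, then $\|Nv_1-\lambda v_1\|=O(\sqrt{\epsilon/\mu})$ for some $\lambda$ of modulus 1.
\end{lemma}
\begin{proof}
We may assume $\epsilon\le\mu$. Let $\theta=\Theta(\cdot,\cdot,\cdot,v_4)$. By maximality, $\theta(a,v_2,v_3)=\mu\ip{a,v_1}$, and likewise in the other two arguments.

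If $\rho(N,U,1,1)\le\epsilon$, then $N^{\pm1}$ in the first argument of $\theta$ can be traded for $U^{\mp1}$ in the second, with error $\epsilon$. The same applies to the third argument. Let $R_1$ be $(N+N^{-1})/2$ or $(N-N^{-1})/(2i)$. We obtain Hermitian contractions $R_2,R_3$ such that, on unit vectors,
\[ \theta(R_1a,b,c)=\theta(a,R_2b,c)+O(\epsilon)=\theta(a,b,R_3c)+O(\epsilon). \]

Let $t=\ip{R_1v_1,v_1}$, $S_j=1+(R_j-t)/4$ and $\tau=\|(R_1-t)v_1\|^2/16\le1/4$. Since $\|R_1-t\|\le2$, expanding gives
\[ \|S_1v_1\|^2=1+\tau,\qquad \ip{S_1^3v_1,v_1}\ge1+\tfrac52\tau. \]
Also $\mu\|S_2v_2\|^2=\theta(v_1,S_2^2v_2,v_3)=\mu(1+\tau)+O(\epsilon)$, and the same holds for $S_3v_3$. Therefore
\[ \mu(1+\tfrac52\tau)-O(\epsilon)\le|\theta(S_1v_1,S_2v_2,S_3v_3)|\le\mu(1+\tau)^{3/2}+O(\epsilon)\le\mu(1+2\tau)+O(\epsilon). \]
So $\tau=O(\epsilon/\mu)$ for both choices of $R_1$. Hence $Nv_1$ is within $O(\sqrt{\epsilon/\mu})$ of a multiple of $v_1$. As $\|Nv_1\|=1$, the multiplier can be taken to have modulus 1.
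\end{proof}

We also need the structure of functions whose box norm is almost 1. The proof is in Appendix~\ref{app:stable}. For a function $\phi$ of modulus 1, write $\phi_s(p)=\phi(p^s)/\phi(p)$.

\begin{lemma}\label{lem:stable}
Let $\phi$ have modulus 1 on a cell $X\times Y$ with direction $V$. Suppose that
\[ \E\,|\phi_s(x,y)\phi_s(\tilde x,\tilde y)-\phi_s(\tilde x,y)\phi_s(x,\tilde y)|\le\epsilon \]
for independent $x,\tilde x\in X$, $y,\tilde y\in Y$ and $s\in V$. Then $\phi$ is within $O(\epsilon)$ in $L^1$ of a function $a(x)b(y)c(x+y)(-1)^{B(x,y)}$, where $|a|=|b|=|c|=1$ and $B$ is bilinear.
\end{lemma}

\subsection{Frames}

We now begin the proof of Theorem~\ref{thm:inverse}. Let $m=\lceil\delta^{-C_0}\rceil$ for a large absolute constant $C_0$. Call a quantity \emph{small} if it is at most $\delta^{-O(1)}m^{-\Omega(1)}$, with constants independent of $C_0$. There are boundedly many estimates below, so by choosing $C_0$ last we can make every small quantity less than any prescribed power of $\delta$.

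We write $A\approx A'$ if the distance between $A$ and $A'$ is small in expectation over all the variables not yet fixed. By Markov's inequality, we may fix random choices while keeping a bounded number of such statements. In this section, $K=m^{O(1)}$ is at least $m$ and at least the number of bits of each coloring used.

Let $\ell_z=\{(x,y)\in H\times H:x+y=z\}$. For $p=(x,y)$, define $\Psi_p\in L^2(H\times H)$ by
\[ \Psi_p(h,k)=f(x+h,y)f(x,y+k)f(x+h,y+k), \]
and let $L(p,q)=\ip{\Psi_p,\Psi_q}$. Fix $s,s'$ and put $G(p)=f(p^s)f(p^{s'})$. Then
\begin{equation}\label{eq:product}
L(p^s,p^{s'})=\E_{x'',y''}\,G(x,y'')\,G(x'',y'')\,G(x'',y),
\end{equation}
which is an average of products $a(x)b(y)$ with $|a|,|b|\le1$.

Choose $s_1,\dots,s_m\in H$ independently at random. The \emph{frame} at $p\in\ell_z$ is the map
\[ M_p:\C^m\to L^2(\ell_z),\qquad M_pv=m^{-1/2}\sum_jv_j\,L(\cdot,p^{s_j}). \]
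It satisfies $\|M_pv\|_\infty\le\|v\|$ and $\|M_p\|_{\HS}\le1$. Let $J_z=M_{(0,z)}$.

Define $\mc E_z:L^2(H\times H)\to L^2(\ell_z)$ by $(\mc E_z\psi)(q)=\ip{\psi,\Psi_q}$, so that $\|\mc E_z\|_{\HS}\le1$. Then $M_pM_p^*=\mc E_z\Sigma_p\mc E_z^*$, where $\Sigma_p$ is the mean of $\Psi_q\Psi_q^*$ over $q=p^{s_1},\dots,p^{s_m}$. These points are independent and uniform on $\ell_z$. So, in expectation, $\Sigma_p$ is within Hilbert--Schmidt distance $m^{-1/2}$ of an operator depending only on $z$. Hence $\E\|M_pM_p^*-J_zJ_z^*\|_{\tr}\le2m^{-1/2}$. Fact~\ref{fact:uhlmann} gives unitary matrices $U(p)$ with
\begin{equation}\label{eq:frame}
M_p\approx J_zU(p)
\end{equation}
in Hilbert--Schmidt norm.

A \emph{rectangle} $r=(x,x',y,y')\in H^4$ has corners
\[ p_1=(x,y),\quad p_2=(x',y),\quad p_3=(x,y'),\quad p_4=(x',y'), \]
with $p_i\in\ell_{z_i}$. Let $r^s$ be obtained by adding $s$ to all four entries. Define 4-linear forms of norm at most 1 by
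\[ \Theta_r(v_1,\dots,v_4)=\E_{s\in H}\prod_i(M_{p_i}v_i)(p_i^s),\qquad T_r(v_1,\dots,v_4)=\E_{s\in H}\prod_i(J_{z_i}v_i)(p_i^s). \]
Write $U(r)=(U(p_i))_i$. By definition, and by~\eqref{eq:frame},
\begin{equation}\label{eq:T}
T_{r^s}=T_r\ \text{ for all } s,\qquad \Theta_r\approx T_r\circ U(r).
\end{equation}

\paragraph{The forms are determined by colors.} Substitute~\eqref{eq:product} into the definition of $\Theta_r$. This writes $\Theta_r$ as an average, over a parameter independent of $r$, of tensors with entries
\[ m^{-2}\prod_{i=1}^4a_{i,j_i}(x_i)\,b_{i,j_i}(y_i),\qquad\text{where } p_i=(x_i,y_i). \]
Each of these tensors has Hilbert--Schmidt norm at most 1. Sampling $m$ values of the parameter therefore costs an expected error of at most $m^{-1/2}$. Round the resulting $O(m^2)$ functions $a,b$ to multiples of $1/m$ in $[-1,1]$, at a further cost $O(1/m)$. Their values form an $m^{O(1)}$-bit coloring $\xi$ of $H$, and
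\begin{equation}\label{eq:colors}
\Theta_r\approx\Theta^*\big(\xi(x),\xi(x'),\xi(y),\xi(y')\big)
\end{equation}
for some forms $\Theta^*(\cdot)$ of norm at most 1.

\paragraph{The forms are large.} For $p\in\ell_z$, let $f^*(p)=\E_{q\in\ell_z}L(p,q)f(q)$. Then $\ip{f,f^*}\ge\delta^8$. By Gowers--Cauchy--Schwarz, $\delta^{16}\le\ip{f^*,f^*}\le\|f^*\|_{H\times H}$. The vector $v=(m^{-1/2}f(p^{s_j}))_j$ has norm at most 1, and sampling gives $M_pv\approx f^*$ in $L^2(\ell_z)$.

Fix the $s_j$ and $\xi$ so that this statement and~\eqref{eq:frame}--\eqref{eq:colors} hold. Since $\E_r|\E_s\prod_if^*(p_i^s)|\ge\|f^*\|_{H\times H}^8$, we get
\[ \E_r\|\Theta_r\|\ge\delta^{128}/2. \]

\subsection{Reducing to a Single Form}

Let $e_0(r)\le6$ be the sum of the errors in~\eqref{eq:frame} at $p_1$, in~\eqref{eq:T} and in~\eqref{eq:colors}. Let $\epsilon\ge1/m$ be a small upper bound for $\E e_0$. Apply Proposition~\ref{prop:unif} to $H^4$ with $\Phi(r)=(\sqrt\epsilon\,\|\Theta_r\|-e_0(r))/6$. We get a cell $X\times X'\times Y\times Y'$, with direction $V_1$, such that $\xi$ is $K$-mixing on all four cosets. On this cell,
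\[ \sqrt\epsilon\,\E\|\Theta_r\|-\E e_0\ge\sqrt\epsilon\,\delta^{128}/2-7\epsilon\ge\sqrt\epsilon\,\delta^{128}/4. \]
Thus $\E e_0\le\sqrt\epsilon$ is small, and $\E\|\Theta_r\|\ge\delta^{128}/4$. From now on, $r$ is uniform in this cell.

Apply Lemma~\ref{lem:reloc} to the four cosets. It gives a shift $w$, colors $c_1,\dots,c_4$, and a relocated rectangle $\hat r$ with corners $\hat p_i$. Put $\Theta=\Theta^*(c_1,\dots,c_4)$, and define
\[ S_i(p_i)=U(\hat p_i)^{-1}U(\hat p_i^{\,w}),\qquad U_i(p_i)=U(p_i)S_i(p_i). \]
The rectangles $r$, $\hat r$ and $\hat r^w$ are all uniform. So~\eqref{eq:T} and~\eqref{eq:colors} give
\[ T_r\circ(U_i(p_i))_i\approx\Theta_r\circ(S_i(p_i))_i\approx\Theta_{\hat r}\circ(S_i(p_i))_i\approx T_{\hat r}\circ U(\hat r^w)\approx\Theta_{\hat r^w}\approx\Theta. \]
Fix the random choices so that
\[ e_1(r)=\|T_r\circ(U_i(p_i))_i-\Theta\| \]
is small on average. Then $\mu=\|\Theta\|\ge\delta^{128}/8$. We use the functions $\rho,\rho_2,\rho_3,\rho_*$ of Section~\ref{sec:sym} for this form $\Theta$.

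\subsection{Reducing to a Scalar Function}

For $s\in V_1$, put $g_i(p_i,s)=U_i(p_i)^{-1}U_i(p_i^s)$ and $g(r,s)=(g_i(p_i,s))_i$. Since $T_r=T_{r^s}$,
\begin{equation}\label{eq:transport}
\rho(g(r,s))\le e_1(r)+e_1(r^s).
\end{equation}
If $\tilde r$ is obtained from $r$ by replacing $y$ with $\tilde y$, the last two entries of $g(r,s)^{-1}g(\tilde r,s)$ are the identity. So, for independent $x,y,\tilde y,s$,
\begin{equation}\label{eq:ratio}
\rho_2\big(g_1((x,y),s)^{-1}\,g_1((x,\tilde y),s)\big)\approx0.
\end{equation}
Replacing $x$ instead gives the corresponding statement for $\rho_3$.

Choose $(x_0,y_0)\in X\times Y$ at random, and put
\[ \Gamma(x)=g_1((x_0,y_0),x+x_0),\qquad P(z)=U_1(x_0,x_0+z). \]
For $p=(x,y)\in\ell_z$ and $s=x+x_0$, we have $P(z)^{-1}U_1(p)=g_1((x_0,y+s),s)$. The variables $x_0,y_0,y+s,s$ are independent and uniform, so~\eqref{eq:ratio} applies. Together with the same construction in which $x$ and $y$ exchange roles, this gives
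\begin{equation}\label{eq:pinned}
U_1(p)=P(z)\Gamma(x)N(p)=P'(z)\Gamma'(y)N'(p),
\end{equation}
where, using also~\eqref{eq:transport},
\[ e_2(p)=\rho_2(N(p))+\rho_3(N'(p))+\rho_*(\Gamma(x))+\rho_*(\Gamma'(y))\approx0. \]
Fix $x_0,y_0$. Round $\Gamma$ and $\Gamma'$ to a $1/m$-net of the unitary group, absorbing the errors into $N$ and $N'$. They are now $m^{O(1)}$-bit colorings of $X$ and $Y$.

Apply Proposition~\ref{prop:unif} with $\Phi(r)=-(e_0(r)+e_1(r)+e_2(p_1))/16$. We get a subcell on which $\Gamma,\Gamma'$ are $K$-mixing and $e_0,e_1,e_2$ are still small on average. Its direction is the subspace $V$ of the theorem, and has codimension $m^{O(1)}$ in $H$. We reuse the names $X,X',Y,Y'$ for its cosets, and take all further averages over rectangles in this subcell.

Apply Lemma~\ref{lem:reloc} to $\Gamma$ and $\Gamma'$, leaving $x'$ and $y'$ in place. Hats and $w$ now refer to this second relocation. Let $\Gamma_0,\Gamma_0'$ be the sampled colors, and put $\tilde U_i(p_i)=U_i(p_i)g_i(\hat p_i,w)$. By~\eqref{eq:transport},
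\begin{equation}\label{eq:newT}
T_r\circ(\tilde U_i(p_i))_i\approx\Theta\circ g(\hat r,w)\approx\Theta.
\end{equation}
By~\eqref{eq:pinned}, and since $\Gamma(\hat x)=\Gamma(x)$,
\[ \tilde U_1(p)=P(z)\cdot\Gamma(x)N(p)N(\hat p)^{-1}\Gamma(x)^{-1}\cdot\Gamma(\hat x+w)\cdot N(\hat p^{\,w}). \]
Except with probability $1/K$, we have $\Gamma(\hat x+w)=\Gamma_0$. Hence~\eqref{eq:conj} shows that $\tilde U_1(p)=P(z)\Gamma_0\tilde N(p)$ with $\rho_2(\tilde N(p))\approx0$. In the same way, $\tilde U_1(p)=P'(z)\Gamma_0'\tilde N'(p)$ with $\rho_3(\tilde N'(p))\approx0$.

Fix the random choices, and define $\tilde g_i$ and $\tilde g$ from the $\tilde U_i$ as before. For $p\in X\times Y$ and $s\in V$,
\[ \tilde g_1(p,s)=\tilde N(p)^{-1}\tilde N(p^s)=\tilde N'(p)^{-1}\tilde N'(p^s). \]
So both $\rho_2$ and $\rho_3$ of $\tilde g_1(p,s)$ are small on average.

Choose unit vectors with $\Theta(v_1,\dots,v_4)=\mu$. By Lemma~\ref{lem:eigen}, the vectors $\tilde U_1(p)v_1$ and $\tilde U_1(p^s)v_1$ agree up to a phase, with small expected error. Taking the best reference point on each line, we get unit vectors $u_z$ for $z\in X+Y$, and a function $\phi$ of modulus 1, with
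\begin{equation}\label{eq:phi}
\tilde U_1(p)v_1\approx\phi(p)u_z,\qquad\text{and hence}\qquad \tilde g_1(p,s)v_1\approx\phi_s(p)v_1.
\end{equation}

Let $\tilde r$ be obtained from $r$ by replacing $x$ with an independent $\tilde x$. Then $\tilde g(r,s)^{-1}\tilde g(\tilde r,s)$ has the form $(W_1,1,W_3,1)$, where $W_3$ does not depend on $y$. By~\eqref{eq:newT}, it has small $\rho$ on average. Evaluating at $(v_1,\dots,v_4)$ and using~\eqref{eq:phi}, we find
\[ \phi_s(x,y)/\phi_s(\tilde x,y)\approx\Theta(v_1,v_2,W_3v_3,v_4)/\mu. \]
The right side does not depend on $y$. Comparing two independent values of $y$ verifies the hypothesis of Lemma~\ref{lem:stable}, with a small error. Thus
\begin{equation}\label{eq:phi0}
\phi(x,y)\approx\phi_0(x,y):=a(x)b(y)c(x+y)(-1)^{B(x,y)}.
\end{equation}

\subsection{Returning to the Original Function}

For $z\in X+Y$, define $\sigma=J_zu_z$ on the whole line $\ell_z$. Then $|\sigma|\le1$. Moreover, $|T_r(u_{z_1},\cdot,\cdot,\cdot)|\le\|\sigma\|_{L^2(\ell_{z_1})}$ on unit vectors. So~\eqref{eq:newT} and~\eqref{eq:phi} give $\E_z\|\sigma\|_{L^2(\ell_z)}\ge\mu/2$.

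On $\ell_z$ we have $\sigma=\mc E_z\psi$ with $\|\psi\|_2\le1$, and so $\|\sigma\|_2^2\le\|\mc E_z^*\sigma\|_2$. Therefore
\begin{equation}\label{eq:cube}
(\mu/2)^4\le\E_{z\in X+Y}\,\E_{q,q'\in\ell_z}\,\E_{h,k\in H}\ \sigma(q)\overline{\sigma(q')}\,\Psi_q(h,k)\Psi_{q'}(h,k).
\end{equation}
Write $q=(x,y)$, $q'=(x_*,x_*+z)$ and $k=y+y_*$. Then $h,x_*,y_*$ are uniform in $H$ and independent of $q$. Also
\begin{align*}
\Psi_q(h,k)&=f(x+h,y)\,f(x,y_*)\,f(x+h,y_*),\\
\Psi_{q'}(h,k)&=f(x_*+h,x_*+z)\,f(x_*,x+x_*+y_*)\,f(x_*+h,x+x_*+y_*).
\end{align*}
So for fixed $h,x_*,y_*$, the integrand in~\eqref{eq:cube} is $\sigma(q)f(q+(h,0))$ times 1-bounded functions of $x$ and of $z$.

Now sample $q$ as $p^s$, with $p$ uniform in $C=X\times Y$ and $s$ uniform in $H$. We have $\tilde U_1(p)v_1=U(p)v(p)$, where $v(p)=S_1(p)g_1(\hat p,w)v_1$. This unit vector depends only on the colors $(\xi,\Gamma)$ of the first entry of $p$ and $(\xi,\Gamma')$ of the second. By~\eqref{eq:frame}, \eqref{eq:phi} and~\eqref{eq:phi0},
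\[ \sigma(p^s)\approx\overline{\phi_0(p)}\,(M_pv(p))(p^s)=\overline{\phi_0(p)}\ \E_{j\in[m]}\,\sqrt m\,v(p)_j\,L(p^s,p^{s_j}). \]
Insert this in~\eqref{eq:cube}, and expand $L$ by~\eqref{eq:product}. We obtain
\[ \frac{\mu^4}{32}\le\E_{h,s\in H}\,\E_j\,\sup_{a,b,c}\Big|\E_{p=(x,y)\in C}\ f\big(p+(h+s,s)\big)\,\sqrt m\,v(p)_j\,a(x)b(y)c(x+y)(-1)^{B(x,y)}\Big|, \]
where $a,b,c$ range over 1-bounded complex functions. Splitting them into real and imaginary parts and using convexity, we may take them to be $\pm1$-valued, at the cost of a factor 8.

The function multiplying $f$ is then measurable with respect to an $(m^{O(1)},1)$-factor on the cell $C'=C+(h+s,s)$. Let $\kappa(C')$ be the maximum of $\|\E(f|\mc B)\|_{L^2(C')}$ over all such factors. Since $v(p)$ is a unit vector, $\E_j\|\sqrt m\,v(\cdot)_j\|_{L^2(C)}\le1$. So Cauchy--Schwarz gives $\E_{h,s}\,\kappa(C')\ge\mu^4/256$.

The cell $C'$ is uniform among the cells of $H\times H$ with direction $V$, and $\mu\ge\delta^{128}/8$. This proves Theorem~\ref{thm:inverse}.\qed

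\section{Counting Squares}\label{sec:count}

We prove the following stronger form of Theorem~\ref{thm:squares}.

\begin{theorem}\label{thm:count}
If $A\subseteq H\times H$ has density at least $\alpha>0$, then some cell $C$ of codimension at most $(2/\alpha)^{O(1)}$ satisfies $\Sq_C(\ind_A)\ge\frac12(\alpha/2)^{128}$.
\end{theorem}

\subsection{Counting in a Model}

The next lemma adapts the convexity argument that finds complete partite subhypergraphs~\cite{Erd64}. A similar passage to independent colors was used for corners by Mandache~\cite{Man21}. The additional point here is the constraint on the $\beta_j$.

\begin{lemma}\label{lem:model}
Let $\Omega_1,\Omega_2,\Omega_3$ be finite probability spaces, with maps $q_i:\Omega_i\to\F_2^k$. Let $F:\Omega_1\times\Omega_2\times\Omega_3\times\F_2^k\to[0,1]$ have mean $\gamma$. Draw $a,a'\in\Omega_1$, $b,b'\in\Omega_2$ and $c,c'\in\Omega_3$ independently. Then draw $\beta_0,\dots,\beta_3\in\F_2^k$ uniformly subject to
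\begin{equation}\label{eq:twist}
\beta_0+\beta_1+\beta_2+\beta_3=q_1(a)+q_1(a')+q_2(b)+q_2(b')+q_3(c)+q_3(c').
\end{equation}
Then
\[ \E\,F(a,b,c,\beta_0)F(a',b,c',\beta_1)F(a,b',c',\beta_2)F(a',b',c,\beta_3)\ge\gamma^{64}. \]
\end{lemma}
\begin{proof}
In $\Omega_1\times\F_2^k$, consider the random quadruple
\[ (a,u),\quad(a,u+t+q_1(a)),\quad(a',u'),\quad(a',u'+t+q_1(a')), \]
where $u,u',t$ are independent and uniform. For any function $N\ge0$, the expected product of $N$ over this quadruple is
\[ \E_t\big(\E_{a,u}N(a,u)N(a,u+t+q_1(a))\big)^2\ge\big(\E_a(\E_uN(a,u))^2\big)^2\ge(\E N)^4. \]
Take independent quadruples of this kind for the three spaces, and put
\[ \tilde F((a,u_1),(b,u_2),(c,u_3))=F(a,b,c,u_1+u_2+u_3). \]
Applying the inequality to one quadruple at a time shows that the product of $\tilde F$ over all 64 triples has mean at least $\gamma^{64}$.

Keep only four triples, which use each member of each quadruple once and have the color patterns in the statement. This can only increase the product. Given the colors, the $\F_2^k$-entries of each quadruple are uniform subject to their sum. So the four resulting values $\beta_j$ are uniform subject to~\eqref{eq:twist}.
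\end{proof}

\subsection{Comparing a Factor with Its Model}

The \emph{skew rank} of a bilinear form $B$ on $V$ is the rank of $\omega(u,v)=B(u,v)+B(v,u)$ on $V$. It drops by at most $2d$ on a subspace of codimension $d$. We use the symmetry argument of~\cite{GT08,Sam07} in the following form.

\begin{lemma}\label{lem:skew}
Let $X\times Y$ be a cell on whose direction $B$ has skew rank $R$. For real $a,b,c$ bounded by 1,
\[ |\E_{x\in X,\,y\in Y}\,a(x)b(y)c(x+y)(-1)^{B(x,y)}|\le2^{-R/4}. \]
\end{lemma}
\begin{proof}
Translate so that $X=Y=V$. By Cauchy--Schwarz, the square of the left side is at most
\[ \E_{x,y,y'}\,b(y)b(y')c(x+y)c(x+y')(-1)^{B(x,y+y')}. \]
Put $x=u+y+y'$. For fixed $u$, the integrand is $(-1)^{\omega(y,y')}$ times 1-bounded functions of $y$ and of $y'$. Its average is at most $2^{-R/2}$.
\end{proof}

\begin{lemma}\label{lem:factorcount}
Let $\mc B$ be a $(t,k)$-factor on $C=X\times Y$, and let $K\ge\max(2t,2)$. Write $q(v)=(B_i(v,v))_{i\le k}$. Suppose that:
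\begin{enumerate}
\item each of the three colorings is $K$-mixing and determines $q$ on its coset;
\item every nontrivial linear combination of the $B_i$ has skew rank at least $4(6t+4k+K)$ on the direction of $C$.
\end{enumerate}
If $F:C\to[0,1]$ is $\mc B$-measurable and $\E_CF\ge\gamma+4/K$ with $\gamma\ge0$, then $\Sq_C(F)\ge\gamma^{64}-4/K$.
\end{lemma}
\begin{proof}
For a random square, put $x'=x+w$, $y'=y+w$, $z=x+y$ and $z'=z+w$. Let $\beta_0,\dots,\beta_3$ be the values of $(B_i)_i$ at $(x,y),(x',y),(x,y'),(x',y')$. We show that the six colors and the $\beta_j$ are jointly within $4/K$, in $\ell_1$, of the distribution in Lemma~\ref{lem:model}. This suffices. Indeed, view $F$ as a function of colors and form values, equal to zero on empty atoms. Its mean in the model is then at least $\gamma$, and Lemma~\ref{lem:model} applies.

\emph{The colors.} The variables $x,y,z'$ are independent, with $x'=y+z'$ and $y'=x+z'$. Given $z'$, mixing shows that $\zeta(z)$ has dependence at most $1/K$ with $(y,\xi(x),\eta(x+z'))$. These data determine the other five colors. Next, given $y$, the color $\eta(y')$ has dependence at most $1/K$ with $(z',\xi(x))$, which determines the remaining four. Finally, given $x$, the color $\xi(x')$ has dependence at most $1/K$ with $(z',\eta(y))$. So the six colors are within $3/K$ of being independent.

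\emph{The forms.} By bilinearity,
\[ \beta_0+\beta_1+\beta_2+\beta_3=q(w)=q(x)+q(x')+q(y)+q(y')+q(z)+q(z'), \]
which is~\eqref{eq:twist}. A character of $(\beta_0,\dots,\beta_3)$ has the form
\[ (-1)^{B^0(x,y)+B^1(x',y)+B^2(x,y')+B^3(x',y')}, \]
where the $B^j$ are linear combinations of the $B_i$. If the four combinations coincide, the character is determined by the colors through~\eqref{eq:twist}.

Otherwise, $B^0+B^j$ is a nontrivial combination for some $j\in\{1,2,3\}$. Multiply the character by the indicator that the six colors take given values. Condition on $y'$, $x'$ or $z'$ when $j=1$, $2$ or $3$ respectively. As a function of $(x,y)$, the product now has the shape in Lemma~\ref{lem:skew}. The bilinear form is $B^0+B^j$ for $j=1,2$, and $B^0(x,y)+B^3(y,x)$ for $j=3$. In each case it has the skew rank of $B^0+B^j$, so the average is at most $2^{-6t-4k-K}$ in absolute value.

By Fourier inversion, resampling the $\beta_j$ uniformly subject to~\eqref{eq:twist} changes the probability of each of the at most $2^{6t+4k}$ outcomes by at most $2^{-6t-4k-K}$. The total change is at most $2^{-K}\le1/K$.
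\end{proof}

\subsection{The Energy Increment}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $\gamma=\alpha^2/4$ and $\delta=\gamma^{64}/16$. Let $D$ be given by Theorem~\ref{thm:inverse}, enlarged by 1 so that the theorem applies on any cell. Put
\[ k=2D,\qquad t=2D(D+4),\qquad K=\max(2t,\lceil1/\delta\rceil). \]
Let $d=K^{O(1)}$ be the codimension bound in Proposition~\ref{prop:unif}, and let $R=2d+4(6t+4k+K)$. All these parameters are $(2/\alpha)^{O(1)}$.

We maintain a cell $C$, and a factor $\mc B$ on it whose colorings determine $B_i(v,v)$ for each of its forms. Write $F=\E(\ind_A|\mc B)$, and call $\E_CF^2$ the \emph{energy}. If we split $C$ into subcells and refine the factor on each, the average energy does not decrease. Start with $H\times H$ and the trivial factor, whose energy is at least $\alpha^2$. Repeat the following round.

\begin{enumerate}
\item \emph{Remove forms of low skew rank.} Suppose that a nontrivial combination $B$ of the forms has skew rank less than $R$. Then $B$ is symmetric on a subspace $V'$ of codimension less than $R$. Move to a subcell with direction $V'$ and no smaller energy.

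In coordinates on $V'$, lifted to $\{0,1\}$, put
\[ Q(u)=\sum_iB_{ii}u_i+2\sum_{i<j}B_{ij}u_iu_j\pmod4. \]
Then $Q(u+v)-Q(u)-Q(v)=2B(u,v)$ modulo 4. So, after adding at most three bits to each coloring, the colors determine $B(x,y)$ on the subcell. Delete one of the forms that occur in $B$. The new factor refines the old one. Repeat this step for as long as possible.

\item \emph{Make the colorings mixing.} Apply Proposition~\ref{prop:unif} with $\Phi=2F\ind_A-F^2$. The mean of $\Phi$ is the current energy, and on any subcell the energy is at least the mean of $\Phi$. So the energy drops by at most $1/K$. All skew ranks remain at least $R-2d$.

\item \emph{Stop, or increase the energy.} Recompute $F$, and let $f=\ind_A-F$. If $\|f\|_C<\delta$, stop. Otherwise apply Theorem~\ref{thm:inverse} to $f$, and on each subcell join the new factor to $\mc B$. Add one bit to each coloring, recording $B(v,v)$ for the new form $B$. By Pythagoras' theorem, the average energy grows by at least $1/D$. Move to a subcell that attains at least this average.
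\end{enumerate}

A completed round gains at least $1/D-1/K\ge1/(2D)$, so at most $2D$ rounds are completed. At most $2D$ forms are ever added or deleted. Hence we never have more than $t$ bits or $k$ forms, and the total codimension is $(2/\alpha)^{O(1)}$.

When we stop,
\[ \E_CF\ge\E_CF^2\ge\alpha^2-1/K\ge\gamma+4/K. \]
By Fact~\ref{fact:gvn} and Lemma~\ref{lem:factorcount},
\[ \Sq_C(\ind_A)\ge\Sq_C(F)-4\delta\ge\gamma^{64}-8\delta=\tfrac12(\alpha/2)^{128}.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:squares}]
Let $A$ have density $\alpha>0$ and no nontrivial square. Take the cell $C$ from Theorem~\ref{thm:count}, with direction $V$. Only $w=0$ contributes to $\Sq_C(\ind_A)$, so $2^{-\dim V}\ge\frac12(\alpha/2)^{128}$. Since $\dim V\ge n-(2/\alpha)^{O(1)}$, we get $n\le(2/\alpha)^{O(1)}$.
\end{proof}

\section{Parallel Repetition for GHZ-Supported Games}\label{sec:games}

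Fix a deterministic strategy for $\mc G^{\otimes n}$, and identify the questions $(x,y,x+y)$ with the point $(x,y)\in H\times H$. We recall the link with squares from~\cite{GHMRZ21,LLM26}.

\begin{lemma}\label{lem:hard}
Consider a square of width $w$, and a coordinate $i$ with $w_i=1$. If the strategy wins coordinate $i$ at $j$ points of the square, then some strategy for $\mc G$ wins on $j$ of the four triples in $\mc S$.
\end{lemma}
\begin{proof}
On the square, each player has two possible inputs, and these differ in coordinate $i$. Given a question in $\mc G$, the player picks the input whose $i$th bit is that question, and returns the $i$th answer. The four triples in $\mc S$ lead to the four points of the square.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\val(\mc G)<1$, no strategy for $\mc G$ wins on all of $\mc S$. By Lemma~\ref{lem:hard}, the set $A$ of points at which every coordinate is won contains no nontrivial square. For uniform questions, Theorem~\ref{thm:squares} gives the result.

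In general, the query distribution is a mixture in which the uniform distribution on $\mc S$ has weight $4\theta$. Let $I$ be the set of coordinates drawn from the uniform part. Condition on $I$ and on the questions outside $I$. The corresponding section of $A$ is a subset of $\F_2^I\times\F_2^I$ with no nontrivial square. By the Chernoff bound, $\Pr[|I|<2\theta n]\le e^{-\theta n/2}$. So the winning probability is at most
\[ 2(2\theta n)^{-c}+e^{-\theta n/2}=O((\theta n)^{-c}).\qedhere \]
\end{proof}

\section{A Concentration Bound}\label{sec:conc}

A square constrains only the coordinates in the support of its width. To reach almost all the coordinates, we apply Theorem~\ref{thm:count} repeatedly.

\begin{proof}[Proof of Theorem~\ref{thm:conc}]
Let $A$ be the set of points at which at least $(\val(\mc G)+\epsilon)n$ coordinates are won. Suppose that $A$ has density at least $\alpha_0=n^{-c}$, where $c$ is sufficiently small and $n$ is sufficiently large in terms of $\epsilon$. Put $\alpha_{j+1}=\frac14(\alpha_j/2)^{128}$.

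We build cells $C_j$, subspaces $W_j\le H$, and sets $A_j\subseteq C_j$ of relative density at least $\alpha_j$, such that
\[ p+W_j\times W_j\subseteq A\qquad\text{for all } p\in A_j. \]
Let $I_j$ be the set of coordinates on which $W_j$ vanishes. We will keep $|I_j|\le(2/3)^jn$, and stop once $|I_j|<\epsilon n$. The number of steps is thus bounded in terms of $\epsilon$. So, by the choice of $c$, the codimensions below total at most $\sqrt n$, and $\alpha_j\ge2^{-\sqrt n}$ throughout.

Start with $C_0=H\times H$, $W_0=0$ and $A_0=A$. Suppose that $|I_j|\ge\epsilon n$. Apply Theorem~\ref{thm:count} to $A_j$ inside $C_j$, obtaining a subcell $C_{j+1}$ with direction $V$. For at least an $\alpha_{j+1}$ fraction of $w\in V$, the set
\[ A_{j+1}=\{p\in C_{j+1}:p+\{0,w\}^2\subseteq A_j\} \]
has relative density at least $\alpha_{j+1}$. This gives at least $2^{n-2\sqrt n}$ choices of $w$. By the Chernoff bound, at most $2^ne^{-\epsilon n/36}$ vectors have fewer than $|I_j|/3$ ones in $I_j$. So we can choose $w$ with at least that many ones in $I_j$. Put $W_{j+1}=W_j+\{0,w\}$.

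At the end, $A$ contains a grid $p+W\times W$, where $W$ vanishes on fewer than $\epsilon n$ coordinates. For any other coordinate $i$, choose $w\in W$ with $w_i=1$. The grid is a disjoint union of squares of width $w$. By Lemma~\ref{lem:hard}, coordinate $i$ is won on at most a $\val(\mc G)$ fraction of the grid. The average number of coordinates won on the grid is therefore less than $(\val(\mc G)+\epsilon)n$, which contradicts the definition of $A$. The constant $C$ takes care of small $n$.
\end{proof}

\appendix
\section{Functions of Almost Maximal Box Norm}\label{app:stable}

We extract an approximate cocycle and correct it by averaging, as in Kazhdan's work on approximate representations~\cite{Kaz82}.

\begin{proof}[Proof of Lemma~\ref{lem:stable}]
Translate so that $X=Y=V$. We may assume that $\epsilon$ is below a small absolute constant. In this proof, $\sim$ means that the $L^1$ distance is $O(\epsilon)$.

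Let $\Delta(s)$ be the $L^1$ distance from $\phi_s$ to the nearest product $a_s(x)b_s(y)$ of functions of modulus 1. Fixing $\tilde x,\tilde y$ in the hypothesis shows that $\E_s\Delta(s)\le\epsilon$. The identity
\[ \phi_{s+t}(p)=\phi_s(p)\phi_t(p^s) \]
shows that $\Delta$ is subadditive. Hence $\Delta(s)\le\E_t[\Delta(t)+\Delta(s+t)]\le2\epsilon$ for \emph{every} $s$.

Put $\alpha_{s,t}(x)=a_s(x)a_t(x+s)/a_{s+t}(x)$, and define $\beta_{s,t}(y)$ in the same way from the $b_s$. The same identity gives $\alpha_{s,t}(x)\beta_{s,t}(y)\sim1$ for all $s,t$. So there are constants $\kappa(s,t)$ of modulus 1 with $\alpha_{s,t}\sim\kappa(s,t)$ and $\beta_{s,t}\sim1/\kappa(s,t)$.

Let $d$ denote the coboundary operator of the group $V$. Since
\[ \alpha_{s,t}(x)\,\alpha_{s+t,u}(x)=\alpha_{t,u}(x+s)\,\alpha_{s,t+u}(x), \]
we have $d\kappa=e^{i\tau}$ for a real function $\tau$ on $V^3$ that is $O(\epsilon)$ everywhere. Now $d\tau$ takes values in $2\pi\mathbb Z$ and is $O(\epsilon)$, so it vanishes. Averaging the equation $d\tau=0$ over its last variable gives $\tau=d\tau'$, with $\tau'=O(\epsilon)$ everywhere. Replacing $\kappa$ by $\kappa e^{-i\tau'}$, we may assume that $\kappa$ is an exact 2-cocycle.

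The ratio $\kappa(s,t)/\kappa(t,s)$ is then an alternating bicharacter. It therefore equals $(-1)^{B(s,t)+B(t,s)}$ for some bilinear $B$. The cocycle $\kappa\cdot(-1)^B$ is symmetric, so it defines an abelian extension of $V$ by the circle. This extension splits because the circle is divisible, so the cocycle is a coboundary. After multiplying each $a_s$ by a constant and dividing $b_s$ by the same constant, we may assume that $\kappa=(-1)^B$.

Now $a'_s(x)=a_s(x)(-1)^{B(x,s)}$ satisfies $a'_s(x)a'_t(x+s)\sim a'_{s+t}(x)$. Fix $x=x_0$ so that this holds on average over $s,t$, and put $a(x)=a'_{x+x_0}(x_0)$. Then $a'_t(x)\sim a(x+t)/a(x)$ on average over $x,t$. Construct $b$ in the same way. On average over $x,y,s$, we obtain
\[ \phi_s(x,y)\sim\frac{a(x+s)b(y+s)}{a(x)b(y)}\,(-1)^{B(x+y,s)}. \]
So the function $\phi'(x,y)=\phi(x,y)(-1)^{B(x+y,x)}/(a(x)b(y))$ satisfies $\phi'(p^s)\sim\phi'(p)$. Choosing the best point on each line gives $\phi'(x,y)\sim c(x+y)$ with $|c|=1$. Finally, $B(x+y,x)=B(x,x)+B(y,x)$. The first term is absorbed into $a$, and the second is the required bilinear form.
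\end{proof}

\end{document}
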